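\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ch}{\mathcal{C}^{1/2-}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathfrak{b}}

\begin{document}

\title{\normalfont\Large Uniqueness in the Skorokhod problem with oblique reflection\\ and irregular input}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Skorokhod problem in a smooth bounded domain of $\R^d$ with a smooth oblique direction of reflection. Solutions are known to exist for every continuous input. We show that they need not be unique, and we give a geometric criterion for uniqueness, under which the penalised paths converge. In the plane, uniqueness holds for all inputs if and only if the direction of reflection and the normal locally turn the same way. In a strongly convex domain of dimension $d\geq3$, it holds if and only if the reflection is normal for some constant scalar product. Otherwise it already fails for an input which is $\beta$-H\"older continuous for every $\beta<\frac12$.\\
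Through a Doss-Sussmann representation, we also disprove the conjecture that normally reflected rough differential equations driven by a scalar signal have at most one solution.
\end{abstract}

\noindent{\sl MSC2020 Subject Classification\/}: 34A60, 60H10, 60L20.

\section{Introduction}

The Skorokhod problem is the deterministic mechanism behind reflected diffusions. Given a smooth domain $D\subset\R^d$, a vector field $\gamma$ on $\partial D$ pointing into $D$, and a continuous path $X$ called the input, one looks for a path $Y$ and a non-decreasing function $K$ such that
\begin{equation}\label{eq:SP}
Y_t=X_t+\int_0^t\gamma(Y_s)\,dK_s,\qquad Y_t\in\overline D,\qquad \int_0^T\mathbf 1_{\{Y_s\notin\partial D\}}\,dK_s=0 .
\end{equation}
When $\gamma$ is the inward normal $\nu$, every continuous input gives exactly one solution. This is due to Skorokhod \cite{Sko}, Tanaka \cite{Tan}, Lions and Sznitman \cite{LS} and Saisho \cite{Sai}. Anderson and Orey \cite{AO} obtained the same conclusion for oblique reflection in a half-space.

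For oblique reflection in a curved domain, Lions and Sznitman \cite{LS} proved in 1984 that a solution exists for every continuous input, and that it is unique if the input has bounded variation. Existence was later extended to domains with corners, moving domains and subdifferential constraints \cite{Cos,DI93,NO,GRR}. For stochastic equations, It\^o's formula gives pathwise uniqueness \cite{LS,DI93}. Uniqueness in \eqref{eq:SP} for a general continuous input is left open in these works. To our knowledge there was neither a proof nor a counterexample, even for a smooth field on the boundary of a ball.

A related question comes from rough paths. Reflected rough differential equations (RDEs) have solutions by a theorem of Aida \cite{Aid}. These are unique in the Young regime \cite{FS} and in dimension one \cite{DGHT,RTT}. Gassiat \cite{Gas} showed that uniqueness fails in dimension two, with a two-dimensional signal and a noise coefficient which vanishes at the starting point. He proposed as a conjecture that uniqueness holds in any dimension if the signal is scalar (Assertion $(\mathbf A)_{d,1,p}$ in \cite{Gas}).

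We answer both questions. Our penalisation step follows, and our comparison step parallels, the approach of Richard, Tanr\'e and Torres \cite{RTT} to one-dimensional reflected RDEs. They replace the reflection by a penalisation, remove the noise by a Doss-Sussmann representation \cite{Dos,Sus}, and compare the solutions of the equation that remains. The comparison works because the lower of two solutions receives the larger push, and the Jacobian of the flow does not change the direction of this push. In higher dimension the Jacobian tilts the push, so that normal reflection becomes oblique. This is the link between the two questions. It remains true that the lower of two solutions is pushed first. If this happens at $x\in\partial D$, their difference $w$ moves towards
\begin{equation}\label{eq:Pi}
\Pi_xw=w-\frac{\nu(x)\cdot w}{\nu(x)\cdot\gamma(x)}\,\gamma(x).
\end{equation}
We show that the comparison argument survives when the projections $\Pi_x$ are locally contractions for a common norm. Conversely, if there is no such norm (and, when $d\geq3$, the boundary has no cylindrical piece), we build an input with two solutions. The criterion is explicit in the plane. In a strongly convex domain of higher dimension it is rigid: up to a linear change of coordinates, only normal reflection is well posed for all continuous inputs.

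Several ingredients have precedents. For polyhedra with a constant direction on each face, Dupuis and Ishii \cite{DI91} derived Lipschitz continuity of the solution map from the existence of a suitable norm, and Krej\v c\'i and Vladimirov \cite{KV} related it to products of projections. Non-uniqueness at the corner of an orthant is classical, see Bernard and El Kharroubi \cite{BEK}. The idea of separating two solutions by infinitely many small oscillations of infinite quadratic variation is Gassiat's \cite{Gas}. Finally, our rigidity theorem is a relative of Kakutani's characterisation of Euclidean norms \cite{Kak} and of the Cartan-Norden theorem in affine geometry \cite{NS}, although the proof uses neither.

\paragraph{Organisation of the paper.} Section~\ref{sec:main} contains the definitions and the statements. In Section~\ref{sec:pen}, solutions are constructed by penalisation and compared with each other. In Section~\ref{sec:non}, we turn unbounded products of projections into inputs with two solutions, which gives the general criterion (Theorem~\ref{th:criterion}) and its planar form (Theorem~\ref{th:plane}). Section~\ref{sec:rigid} deals with H\"older inputs and rigidity (Theorems~\ref{th:B} and~\ref{th:rigid}). Section~\ref{sec:scalar} is the application to scalar signals (Theorem~\ref{th:scalar}). Two technical lemmas are proven in the Appendix.

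\paragraph{Notations.} Smooth means $\mathcal C^\infty$, and the value of the constant $C$ is allowed to change between occurrences. For vectors $u,v$, $u\otimes v$ is the map $w\mapsto(v\cdot w)u$, and $\partial_\xi$ is the derivative in the direction $\xi$. The oscillation of a path on $[s,t]$ is $\osc_{[s,t]}X$, and $\omega_X$ is its modulus of continuity. The $p$-variation of a path or of a sequence is
\[
\|X\|_p=\sup_{t_0<\dots<t_m}\Big(\sum_i|X_{t_{i+1}}-X_{t_i}|^p\Big)^{1/p}.
\]
It satisfies $\|X\|_p^p\leq(\osc X)^{p-1}\|X\|_1$. We write $\Ch$ for the set of paths on $[0,T]$ which are $\beta$-H\"older continuous for every $\beta<\frac12$.

\section{Presentation of the Skorokhod problem and main results}\label{sec:main}

\subsection{Notations and definitions on the boundary}

Throughout, $d\geq2$ and $D\subset\R^d$ is a bounded open set with smooth boundary $\Sigma$. The inward unit normal is $\nu$, and $T_x=\nu(x)^\perp$. The field $\gamma:\Sigma\to\R^d$ is smooth and $\gamma\cdot\nu>0$. Multiplying $\gamma$ by a positive function does not affect $Y$ in \eqref{eq:SP}, so we assume that
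\[
\gamma\cdot\nu=1\quad\text{on }\Sigma .
\]
We extend $\gamma$ to a smooth compactly supported field on $\R^d$. We also fix a smooth function $\rho$ with bounded derivatives such that $D=\{\rho>0\}$, and such that for some $r_0>0$ the set $\{|\rho|<r_0\}$ is a tubular neighbourhood of $\Sigma$ on which $\rho$ is the signed distance. On this set, $\nabla\rho(y)$ is the normal at the point of $\Sigma$ nearest to $y$.

The map $\Pi_x$ in \eqref{eq:Pi} is the projection onto $T_x$ along $\gamma(x)$. A \emph{word} is a finite sequence $\ell=(x_1,\dots,x_m)$ of points of $\Sigma$, called its letters, and we set $\Pi_\ell=\Pi_{x_m}\cdots\Pi_{x_1}$. A \emph{subword} is made of consecutive letters. A \emph{loop} at $x$ is a word that begins and ends with $x$.

\begin{definition}
Condition $(N)$ holds at $x_*\in\Sigma$ if there are a neighbourhood $U$ of $x_*$ in $\Sigma$ and a norm $N$ on $V_U=\operatorname{span}\{\gamma(x):x\in U\}$ such that
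\[
N(\Pi_xw)\leq N(w),\qquad\forall x\in U,\ \forall w\in V_U .
\]
\end{definition}

We say that $\Sigma$ is \emph{nowhere cylindrical} if the normals over any non-empty open subset of $\Sigma$ span $\R^d$. This is the case if $\Sigma$ contains no segment, or if it is real-analytic. Finally, for $\xi,\eta\in T_x$, define
\begin{equation}\label{eq:B}
h_x\xi=\partial_\xi\nu(x),\qquad S_x\xi=\Pi_x\partial_\xi\gamma(x),\qquad B_x(\xi,\eta)=S_x\xi\cdot h_x\eta .
\end{equation}
Both $h_x$ and $S_x$ are endomorphisms of $T_x$, and $h_x$ is symmetric. The domain is \emph{strongly convex} if it is convex and every $h_x$ is invertible.

\subsection{The Skorokhod problem}

\begin{definition}\label{def:SP}
An input is a continuous path $X:[0,T]\to\R^d$ with $X_0\in\overline D$. A solution of $SP(X)$ is a pair $(Y,K)$ of continuous paths satisfying \eqref{eq:SP} for all $t\in[0,T]$, with $K$ non-decreasing and $K_0=0$.
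\end{definition}

Since $dK=\nu(Y)\cdot d(Y-X)$, the path $Y$ determines $K$. The definition is invariant under increasing homeomorphisms of the time interval. The penalised paths are the solutions of the ordinary equations
\begin{equation}\label{eq:pen}
Y^n_t=X_t+\int_0^t\gamma(Y^n_s)\,dK^n_s,\qquad K^n_t=n\int_0^t\rho(Y^n_s)_-\,ds .
\end{equation}

\subsection{Main results}

Recall from \cite{LS} that a Lipschitz input has exactly one solution.

\begin{theorem}\label{th:criterion}
Consider the following properties.
\begin{enumerate}[label=(\roman*)]
\item $SP(X)$ has a unique solution for every input $X$.
\item The map $X\mapsto Y$, defined on Lipschitz inputs, extends continuously to all inputs for the uniform topology.
\item Condition $(N)$ holds at every point of $\Sigma$.
\end{enumerate}
Then (iii)$\Rightarrow$(i)$\Rightarrow$(ii), and under (i) the pair $(Y^n,K^n)$ converges uniformly to the solution. If $d=2$, or if $\Sigma$ is nowhere cylindrical, the three properties are equivalent.
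\end{theorem}

\begin{theorem}\label{th:plane}
Let $d=2$. Then $SP(X)$ has a unique solution for every input if and only if there is $\delta>0$ such that
\begin{equation}\label{eq:twopoint}
\det\big(\nu(x),\nu(y)\big)\,\det\big(\gamma(x),\gamma(y)\big)\geq0
\end{equation}
for all $x,y\in\Sigma$ with $|x-y|<\delta$.
\end{theorem}

For instance, reflection at a constant angle from the normal is well posed in any smooth bounded planar domain. In a disc, uniqueness holds exactly when the direction of $\gamma$ never turns backwards as one goes round the circle.

The next result gives an obstruction which can be read at a single point, and which only needs H\"older inputs.

\begin{theorem}\label{th:B}
Assume that for some $x\in\Sigma$, the form $B_x$ is not both symmetric and non-negative. Then there is an input $X\in\Ch$ such that $SP(X)$ has two distinct solutions. If $d\geq3$, then for every $D$ this occurs for a set of fields $\gamma$ which is $\mathcal C^1$-open and $\mathcal C^\infty$-dense.
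\end{theorem}

\begin{theorem}\label{th:rigid}
Let $d\geq3$. Assume either that $D$ is strongly convex, or that $\Sigma$ is connected, $\Sigma$ and $\gamma$ are real-analytic and $\overline D$ has non-zero Euler characteristic. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $SP(X)$ has a unique solution for every input $X$.
\item $SP(X)$ has a unique solution for every input $X\in\Ch$.
\item There is a constant symmetric positive definite matrix $A$ such that $\gamma=A\nu/(\nu\cdot A\nu)$ on $\Sigma$.
\end{enumerate}
\end{theorem}

In case (iii), the linear map $A^{-1/2}$ turns \eqref{eq:SP} into a problem with normal reflection.

\begin{remark}
The exponent $\frac12$ cannot be increased. The coordinates $(x,s)\mapsto x+s\gamma(x)$ locally turn $SP(X)$, for $X$ of H\"older exponent $\beta>\frac12$, into a normally reflected Young equation in a half-space, which has at most one solution by \cite{FS}. We do not treat the exponent $\frac12$ itself. Nor do we claim that $(N)$ is necessary on cylindrical pieces of the boundary when $d\geq3$.
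\end{remark}

\subsection{Main results for equations driven by a scalar signal}

Let $f$ be a smooth compactly supported vector field on $\R^d$, with flow $(U_r)_{r\in\R}$. Let now $X$ be a real continuous path with $X_0=0$, and consider
\begin{equation}\label{eq:RDE}
dY_t=f(Y_t)\,dX_t+\gamma(Y_t)\,dK_t,\qquad Y_0=y_0\in\overline D .
\end{equation}
The constraints on $(Y,K)$ are those of Definition~\ref{def:SP}. As in \cite{Gas}, the equation is understood in Doss-Sussmann form:
\begin{equation}\label{eq:DS}
Y_t=U_{X_t}(Z_t),\qquad Z_t=y_0+\int_0^tDU_{-X_s}(Y_s)\,\gamma(Y_s)\,dK_s .
\end{equation}
If $X$ is $\beta$-H\"older with $\beta>\frac13$, a Taylor expansion of \eqref{eq:DS} gives
\[
Y_t-Y_s=f(Y_s)(X_t-X_s)+\tfrac12(Df\,f)(Y_s)(X_t-X_s)^2+\int_s^t\gamma(Y)\,dK+R_{s,t},
\]
with $|R_{s,t}|\leq C(t-s)^{3\beta}+C(t-s)^\beta(K_t-K_s)$. So $(Y,K)$ also solves the reflected RDE driven by the geometric lift of $X$.

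Set $u=f\cdot\nu$ on $\Sigma$. At a point $x$ where $u(x)=0$, the vector $f(x)$ is tangent to $\Sigma$, and we define
\[
\kappa(x)=\partial_{f(x)}u(x),\qquad \bb(x)=\partial_{\zeta(x)}u(x),\qquad\text{where }\zeta(x)=\Pi_x\big(\partial_f\gamma-\partial_\gamma f\big)(x).
\]
The inequality $\kappa(x)<0$ says that the orbit of $f$ through $x$ touches $\overline D$ from outside, with a contact of order two.

\begin{theorem}\label{th:scalar}
\begin{enumerate}[label=(\roman*)]
\item Assume that $u(x_*)=0$, $\kappa(x_*)<0$ and $\bb(x_*)<0$ for some $x_*\in\Sigma$. Then there is a scalar signal $X\in\Ch$ such that \eqref{eq:RDE} has two distinct solutions started from $x_*$.
\item Assume that $d=2$, that $f$ does not vanish on $\Sigma$, and that $\bb>0$ on $\{u=0\}$. Then \eqref{eq:RDE} has at most one solution, for every continuous signal and every $y_0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:Gassiat}
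Let $d\geq2$, let $D$ be any smooth bounded domain and let $\gamma=\nu$. There are a vector field $f$, affine on $\overline D$, and a scalar signal $X\in\Ch$ for which \eqref{eq:RDE} has two solutions with the same starting point, at which $f\neq0$. In particular, Assertion $(\mathbf A)_{d,1,p}$ of \cite{Gas} is false for all $d\geq2$ and $p>2$.
\end{corollary}

\section{Existence by penalisation and uniqueness under Condition $(N)$}\label{sec:pen}

Here we prove the first part of Theorem~\ref{th:criterion}. In Subsection~\ref{sub:est}, the penalised paths are estimated uniformly in $n$. In Subsection~\ref{sub:comp}, two solutions are compared according to their distance to the boundary.

\subsection{Uniform (in $n$) estimates on the penalised paths}\label{sub:est}

For $\eps\geq0$, call $(Y,K)$ an \emph{$\eps$-solution} if $Y=X+\int_0^\cdot\gamma(Y)\,dK$ with $K$ continuous and non-decreasing, $K_0=0$, $\rho(Y)\geq-\eps$ and $\int_0^T\rho(Y)_+\,dK=0$. The following lemma is a multidimensional form of the penalisation estimate of \cite{RTT}; bounds like (i) go back to \cite{LS}. Its proof is in the Appendix.

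\begin{lemma}\label{lem:pen}
There is $c>0$, depending only on $D$ and $\gamma$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $(Y,K)$ is an $\eps$-solution and $\osc_{[s,t]}X+\eps\leq c/4$, then $K_t-K_s\leq2(\osc_{[s,t]}X+\eps)$.
\item If $5\omega_X(1/n)<c$, then $(Y^n,K^n)$ is an $\eps$-solution with $\eps=5\omega_X(1/n)$.
\end{enumerate}
\end{lemma}

\begin{corollary}\label{cor:compact}
Let $X^n\to X$ uniformly, let $\eps_n\to0$, and for each $n$ take an $\eps_n$-solution for the input $X^n$. Then a subsequence converges uniformly to a solution of $SP(X)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:pen}(i), the non-decreasing parts are bounded and equicontinuous, hence so are the paths. Extract a uniformly convergent subsequence with limit $(Y,K)$. The associated measures converge weakly to $dK$. Thus $Y=X+\int_0^\cdot\gamma(Y)\,dK$, $\rho(Y)\geq0$ and $\int_0^T\rho(Y)_+\,dK=0$.
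\end{proof}

Applied to \eqref{eq:pen}, the corollary recovers the existence of a solution, and shows that the whole penalised sequence converges when this solution is unique. Applied with $\eps_n=0$, it gives the implication (i)$\Rightarrow$(ii) of Theorem~\ref{th:criterion}.

\subsection{Comparison of two solutions}\label{sub:comp}

The next result only involves $\Sigma$ and $\gamma$ near one point. The sign argument in its proof is the one of the one-dimensional theory \cite{DGHT,RTT}.

\begin{proposition}\label{prop:comp}
Assume that $(N)$ holds at $x_*$. If two solutions $(Y,K)$ and $(\widetilde Y,\widetilde K)$ of $SP(X)$ satisfy $Y_s=\widetilde Y_s=x_*$ for some $s<T$, then $Y=\widetilde Y$ on $[s,s']$ for some $s'>s$.
\end{proposition}

\begin{proof}
Let $U$ and $N$ be given by $(N)$. Using $t+K_t+\widetilde K_t$ as a new time, we may assume that $K$ and $\widetilde K$ are $1$-Lipschitz. Choose $s'$ so that on $[s,s']$ both paths stay in a ball around $x_*$ which lies in $\{|\rho|<r_0\}$ and whose nearest-point projection on $\Sigma$ lies in $U$. On this interval,
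\[
w_t:=Y_t-\widetilde Y_t=\int_s^t\gamma(Y)\,dK-\int_s^t\gamma(\widetilde Y)\,d\widetilde K
\]
is a Lipschitz path in $V_U$. Fix $t\in(s,s')$ at which $K$, $\widetilde K$ and $N(w)$ are differentiable. Let $\lambda$ be any linear form on $V_U$ with $|\lambda|\leq N$ and $\lambda(w_t)=N(w_t)$. The function $N(w)-\lambda(w)$ is minimal at $t$, so
\begin{equation}\label{eq:chain}
\frac{d}{dt}N(w_t)=\lambda\Big(\gamma(Y_t)K'_t-\gamma(\widetilde Y_t)\widetilde K'_t\Big).
\end{equation}
This vanishes if both points are in $D$, so assume that one of them is on $\Sigma$. By the mean value theorem on the segment joining them, there is $z\in U$, within distance $2|w_t|$ of both points, such that
\[
\delta:=\rho(Y_t)-\rho(\widetilde Y_t)=\nu(z)\cdot w_t .
\]
We claim that $\lambda$ can be chosen so that
\begin{equation}\label{eq:sign}
\lambda(\gamma(z))\,(K'_t-\widetilde K'_t)\leq0 .
\end{equation}
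Indeed, Condition $(N)$ gives
\[
\delta\,\lambda(\gamma(z))=\lambda(w_t)-\lambda(\Pi_zw_t)\geq N(w_t)-N(\Pi_zw_t)\geq0 .
\]
If $\delta>0$, then $Y_t\in D$, so $K'_t=0$ and \eqref{eq:sign} holds. The case $\delta<0$ is symmetric. If $\delta=0$, then $\Pi_zw_t=w_t$, and we may replace $\lambda$ by $\lambda\circ\Pi_z$, which vanishes at $\gamma(z)$.

Replacing $\gamma(Y_t)$ and $\gamma(\widetilde Y_t)$ by $\gamma(z)$ in \eqref{eq:chain} costs at most $C|w_t|$. Hence $\frac d{dt}N(w_t)\leq CN(w_t)$ almost everywhere, and Gr\"onwall's lemma gives $w=0$ on $[s,s']$.
\end{proof}

Two solutions cannot separate at a point of $D$, since neither is pushed there. So Proposition~\ref{prop:comp} proves the implication (iii)$\Rightarrow$(i) of Theorem~\ref{th:criterion}.

\section{Construction of inputs with two solutions}\label{sec:non}

The input translates two nearby solutions together as long as both are in $D$. It can therefore bring the lower one to any chosen point $x\in\Sigma$ and press it there, which changes their difference $w$ into approximately $\Pi_xw$. We first describe how to chain infinitely many such moves, and then show that the failure of $(N)$ provides the moves that are needed.

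\subsection{From expanding words to non-uniqueness}

By Taylor's formula for $\rho$, there is $C_0>0$ such that for all $x\in\Sigma$ and all small enough $w$,
\begin{equation}\label{eq:inside}
x+w-s\gamma(x)\in\overline D\qquad\text{whenever }0\leq s\leq\nu(x)\cdot w-C_0|w|^2 .
\end{equation}
Define the continuous map
\[
\Psi_x(w)=w-\operatorname{sign}(\nu(x)\cdot w)\,\big(|\nu(x)\cdot w|-C_0|w|^2\big)_+\,\gamma(x).
\]
It satisfies
\begin{equation}\label{eq:Psi}
|\Psi_x(w)-\Pi_xw|\leq C|w|^2 .
\end{equation}
The following lemma is proven in the Appendix.

\begin{lemma}\label{lem:realise}
Let $(x_i)_{i\geq1}$ be points of $\Sigma$ converging to $x_*$. Let $(w_i)_{i\geq0}$ be non-zero vectors with $w_{i-1}=\Psi_{x_i}(w_i)$ and $\sum_i|w_i|<\infty$. Then there is an input $X$, locally Lipschitz on $(0,T]$, such that $SP(X)$ has two solutions which differ at time $T$. If $(x_i)$ has finite $p$-variation for every $p>2$, one can take $X\in\Ch$.
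\end{lemma}

\begin{proposition}\label{prop:amplify}
Let $x_*\in\Sigma$, let $\|\cdot\|$ be a norm on $\R^d$ and let $\mathcal K\neq\{0\}$ be a closed cone. For $j\geq j_0$, let $\mathcal W_j$ be a finite set of words, whose letters tend uniformly to $x_*$ as $j\to\infty$, and let $A_j>0$ satisfy $\sum_j2^{-j}A_j<\infty$. Assume that for each $w\in\mathcal K$ with $2^{-j-1}\leq\|w\|\leq2^{-j}$, there is $(x_1,\dots,x_m)\in\mathcal W_j$ such that the iterates $w^0=w$, $w^i=\Psi_{x_i}(w^{i-1})$ satisfy
\begin{equation}\label{eq:amplify}
w^m\in\mathcal K,\qquad\|w^m\|\geq3\|w\|,\qquad\sum_{i=0}^m\|w^i\|\leq A_j\|w\| .
\end{equation}
Then the first conclusion of Lemma~\ref{lem:realise} holds. If each $\mathcal W_j$ consists of a single loop $\ell_j$ at $x_*$, and $\sum_j\|\ell_j\|_p<\infty$ for every $p>2$, one can take $X\in\Ch$.
\end{proposition}

\begin{proof}
Call the passage from $w$ to $w^m$ in \eqref{eq:amplify} a step of level $j$. For $J\geq j_0$, start from a vector of $\mathcal K$ of norm $2^{-J}$ and perform steps until the norm exceeds $2^{-j_0}$. List the vectors obtained in reverse order as $v^J_0,\dots,v^J_{k_J}$. They are bounded uniformly in $J$.

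A step of level $j$ ends at a vector of norm at most $2^{-j}A_j$, and this tends to $0$. So a lower bound on $\|v^J_k\|$ gives an upper bound on the level of the step leading to it, and hence a lower bound on $\|v^J_{k+1}\|$. By induction, $\|v^J_k\|\geq c_k>0$ for all $J$ with $k_J\geq k$. In particular $k_J\to\infty$.

By a diagonal extraction, we may assume that for each $k$ the vector $v^J_k$ converges to some $v_k\neq0$, and that the level and the word of the step leading to it are eventually constant. The conditions defining a step are closed, so $v_{k+1}$ leads to $v_k$ by a step. Because of the factor $3$, the levels of these steps are strictly increasing in $k$. Now list all their letters and iterates in reverse order. We obtain sequences $(x_i)$ and $(w_i)$ as in Lemma~\ref{lem:realise}, with $\sum_i\|w_i\|\leq\sum_j2^{-j}A_j$. No $w_i$ vanishes, since $\Psi_x(0)=0$. In the case of loops, the triangle inequality gives $\|(x_i)\|_p\leq\sum_j\|\ell_j\|_p$.
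\end{proof}

\subsection{Necessity of Condition $(N)$ (Proof of Theorem \ref{th:criterion})}

It remains to prove (ii)$\Rightarrow$(iii) when $d=2$ or $\Sigma$ is nowhere cylindrical. Assume that $(N)$ fails at $x_*$. Let $U$ be a connected neighbourhood of $x_*$, small enough that $\nu(x)\cdot\gamma(y)>0$ for $x,y\in U$. Following Rota and Strang \cite{RS}, set
\begin{equation}\label{eq:RS}
N_U(w)=\sup_\ell|\Pi_\ell w|\in[0,\infty],
\end{equation}
where $\ell$ runs over the words with letters in $U$, including the empty one. Then $E=\{N_U<\infty\}$ is a subspace invariant under the $\Pi_x$, $x\in U$, and these are contractions for the norm $N_U$ on $E$. So $E$ does not contain $V_U$.

The normals over $U$ span $\R^d$. This is our assumption if $d\geq3$. If $d=2$ and they did not, then $\nu$ would be constant on $U$. We would have $\Pi_x\Pi_y=\Pi_y$ for $x,y\in U$, and so $E=\R^2$.

We deduce that $E=\{0\}$. Indeed, if $w\in E\setminus\{0\}$, pick $x\in U$ with $\nu(x)\cdot w\neq0$. Then $w-\Pi_xw$ is a non-zero multiple of $\gamma(x)$, so $\gamma(x)\in E$. The same argument with $\gamma(x)$ in place of $w$ gives $\gamma(y)\in E$ for all $y\in U$, a contradiction.

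Thus every unit vector $w$ satisfies $|\Pi_\ell w|>4$ for some word $\ell$ in $U$, and by compactness finitely many words suffice. For each $k$, let $\mathcal F_k$ be such a finite family with letters within distance $1/k$ of $x_*$. By \eqref{eq:Psi}, there are $\theta_k,M_k>0$ such that any $w$ with $|w|\leq\theta_k$ satisfies \eqref{eq:amplify} for some word of $\mathcal F_k$, with the Euclidean norm, $\mathcal K=\R^d$ and $M_k$ in place of $A_j$. Choose $k(j)\to\infty$ so slowly that $2^{-j}\leq\theta_{k(j)}$ and $M_{k(j)}\leq j$ for large $j$. Proposition~\ref{prop:amplify} applies with $\mathcal W_j=\mathcal F_{k(j)}$ and $A_j=j$.

We obtain an input $X$, locally Lipschitz on $(0,T]$, with two solutions $Y\neq\widetilde Y$. For $s>0$, the Lipschitz input $Y_s+X_{\cdot\vee s}-X_s$ has the solution $Y_{\cdot\vee s}$, and the same holds with $\widetilde Y$. Both inputs tend to $X$ as $s\to0$, while their solutions tend to $Y$ and $\widetilde Y$. Hence (ii) fails. \qed

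\subsection{The planar case (Proof of Theorem \ref{th:plane})}

By Theorem~\ref{th:criterion} and the compactness of $\Sigma$, it is enough to prove the following local statement.

\begin{lemma}\label{lem:plane}
Let $d=2$. Condition $(N)$ holds at $x_*$ if and only if \eqref{eq:twopoint} holds for all $x,y$ near $x_*$. In particular it holds if $\Sigma$ is flat near $x_*$, or if $B_{x_*}$ is positive.
\end{lemma}

\begin{proof}
Put $c(x,y)=\nu(x)\cdot\gamma(y)$. The left-hand side of \eqref{eq:twopoint} equals $1-c(x,y)c(y,x)$. If it is negative, the vector $w=\Pi_x\gamma(y)$ is a non-zero combination of $\gamma(x)$ and $\gamma(y)$, and $\Pi_x\Pi_yw=c(x,y)c(y,x)w$ with $c(x,y)c(y,x)>1$. So $(N)$ implies \eqref{eq:twopoint} near $x_*$.

Conversely, assume \eqref{eq:twopoint} on a short arc $U$ around $x_*$, on which $c\geq\frac12$. Let $\theta$ and $\phi$ be continuous determinations of the angles of $\nu$ and $\gamma$, with $|\theta(x)-\phi(y)|<\pi/2$ on $U\times U$. Then
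\[
c(x,y)=\frac{\cos(\theta(x)-\phi(y))}{\cos(\theta(y)-\phi(y))},\qquad\big(\theta(x)-\theta(y)\big)\big(\phi(x)-\phi(y)\big)\geq0 .
\]
Let $x_1,\dots,x_m\in U$ and $x_{m+1}=x_1$. The families $(\theta(x_i))$ and $(\phi(x_i))$ are similarly ordered and $\log\cos$ is concave. So the rearrangement inequality gives
\[
\sum_{i=1}^m\log\cos\big(\theta(x_i)-\phi(x_{i+1})\big)\leq\sum_{i=1}^m\log\cos\big(\theta(x_i)-\phi(x_i)\big),
\]
that is, $\prod_{i=1}^mc(x_i,x_{i+1})\leq1$. If $\perp$ denotes the rotation by $\pi/2$, then $\Pi_x=\nu(x)^\perp\otimes\gamma(x)^\perp$, and therefore
\[
\Pi_{x_m}\cdots\Pi_{x_1}=\Big(\prod_{i=1}^{m-1}c(x_i,x_{i+1})\Big)\,\nu(x_m)^\perp\otimes\gamma(x_1)^\perp .
\]
The scalar factor lies in $(0,2]$. Hence the norm \eqref{eq:RS} is finite and $(N)$ holds.

For the last assertion, note that $B_x(\xi,\xi)=|\gamma(x)|^2\,\partial_\xi\theta\,\partial_\xi\phi$. If this is positive at $x_*$, then $\theta$ and $\phi$ are monotone in the same direction near $x_*$.
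\end{proof}

\section{H\"older inputs and rigidity}\label{sec:rigid}

To obtain inputs in $\Ch$, we need expanding words of small $p$-variation. They are built in Subsection~\ref{sub:loops} by running many times through a small loop. Loops at a single point give Theorem~\ref{th:B}. For Theorem~\ref{th:rigid}, we alternate between loops at two nearby points.

\subsection{Products of projections along small loops}\label{sub:loops}

Fix $x_*\in\Sigma$, and write $P$, $\nu_*$, $\gamma_*$, $T_*$, $h$, $S$ for the objects $\Pi_x$, $\nu$, $\gamma$, $T_x$, $h_x$, $S_x$ at this point. The map $x\mapsto P(x-x_*)$ is a chart of $\Sigma$ near $x_*$, with values in $T_*$. Let $\chi$ be its inverse. Define $a(x)\perp\gamma_*$ and $b(x)\in T_*$ by
\[
\frac{\nu(x)}{\nu(x)\cdot\gamma_*}=\nu_*+a(x),\qquad\frac{\gamma(x)}{\nu_*\cdot\gamma(x)}=\gamma_*+b(x).
\]
The vector $w\in T_x$ with $Pw=v$ is $w=v-(a(x)\cdot v)\gamma_*$. Inserting it in \eqref{eq:Pi} gives
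\[
P\Pi_yw=v-\frac{(a(y)-a(x))\cdot v}{1+a(y)\cdot b(y)}\,b(y).
\]
Both $a$ and $b$ vanish at $x_*$, where $\partial_\xi b=S\xi$ and $\partial_\xi a\cdot v=h\xi\cdot v$ for $v\in T_*$. So if $x=\chi(\xi)$, $y=\chi(\eta)$ and $|\xi|,|\eta|\leq r$, the map $\Pi_y:T_x\to T_y$ reads in the chart
\begin{equation}\label{eq:step}
I-S\eta\otimes h(\eta-\xi)+O(r^2|\eta-\xi|).
\end{equation}
The remainder is uniform in $x_*$.

\begin{lemma}\label{lem:loop}
Let $\xi,\eta\in T_*$ have norm at most $R$, and let $E$ be either $\xi\otimes\xi$ or $\xi\otimes\eta-\eta\otimes\xi$. For every large integer $k$ there is a loop $\ell$ at $x_*$, with at most $k^3+1$ letters, such that
\[
\osc\ell\leq C/k,\qquad\|\ell\|_1\leq Ck,\qquad\big|\Pi_\ell-e^{-SEh}P\big|\leq C/k,
\]
and $|\Pi_{\ell'}|\leq C$ for all subwords $\ell'$. The constant and the threshold on $k$ depend only on $R$, $D$ and $\gamma$.
\end{lemma}

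\begin{proof}
There is a closed polygon $0=\xi_0,\xi_1,\dots,\xi_m=0$ in $T_*$ of bounded length, with $m\leq k$ and
\[
\sum_i\xi_i\otimes(\xi_i-\xi_{i-1})=E+O(1/k).
\]
In the first case take $(0,\xi,0)$. In the second case take $\xi_i=c(i/k)$, where the curve $c(t)=\pi^{-1/2}\big((\cos2\pi t-1)\xi+(\sin2\pi t)\eta\big)$ satisfies $\int_0^1c\otimes dc=E$.

Let $\ell$ start at $x_*$ and run $k^2$ times through the points $\chi(\xi_i/k)$. The first two bounds are clear. By \eqref{eq:step}, one turn acts on $T_*$ as $I-k^{-2}SEh+O(k^{-3})$, which gives the third. Finally, the distances of the factors \eqref{eq:step} to the identity have a bounded sum along $\ell$. This bounds the products over subwords.
\end{proof}

\begin{lemma}\label{lem:spectral}
For large $j$, let $\ell_j$ be a loop at $x_*$ with at most $C2^{j/2}$ letters, such that $|\Pi_{\ell'}|\leq C$ for all its subwords. Assume that $\sum_j\|\ell_j\|_p<\infty$ for every $p>2$, and that $\Pi_{\ell_j}$ converges to a matrix $M$ of spectral radius greater than $1$. Then some input in $\Ch$ has two solutions.
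\end{lemma}

\begin{proof}
Write $w=w^++w^-$ according to the invariant subspaces of $M$ for the eigenvalues of modulus greater than $1$, and at most $1$. After repeating each loop a fixed number of times, we may assume that for some $a\geq4$,
\[
|Mw^+|\geq a|w^+|,\qquad|Mw^-|\leq\tfrac a2|w^-| .
\]
Let $\|w\|=\max(|w^+|,|w^-|)$ and $\mathcal K=\{|w^-|\leq|w^+|\}$. If $w\in\mathcal K$ and $\|w'-Mw\|\leq\|w\|$, then $w'\in\mathcal K$ and $\|w'\|\geq3\|w\|$.

Let $\ell_j=(x_1,\dots,x_m)$ and $\|w\|\leq2^{-j}$, so that $m|w|\leq C2^{-j/2}$. By \eqref{eq:Psi} and the bound on subwords, the iterates of Proposition~\ref{prop:amplify} satisfy
\[
\big|w^i-\Pi_{x_i}\cdots\Pi_{x_1}w\big|\leq C\sum_{l<i}|w^l|^2 .
\]
For large $j$, an induction on $i$ gives $|w^i|\leq C|w|$, and then $|w^m-\Pi_{\ell_j}w|\leq C2^{-j/2}|w|$. So \eqref{eq:amplify} holds on $\mathcal K$ for large $j$, with $A_j=C2^{j/2}$, and Proposition~\ref{prop:amplify} applies.
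\end{proof}

\subsection{The pointwise obstruction (Proof of Theorem \ref{th:B})}

Take $x_*=x$. The trace of $S(\xi\otimes\eta)h$ is $B_x(\xi,\eta)$. If $B_x$ is not symmetric and non-negative, there is thus a matrix $E$ as in Lemma~\ref{lem:loop} with $\operatorname{tr}(SEh)<0$. Then $e^{-SEh}$ has determinant greater than $1$, hence spectral radius greater than $1$. Let $\ell_j$ be the loop of Lemma~\ref{lem:loop} with $k=\lceil2^{j/8}\rceil$. It satisfies $\|\ell_j\|_p^p\leq Ck^{2-p}$, and Lemma~\ref{lem:spectral} gives the first assertion.

Now let $d\geq3$, and let $x$ be a point of $\Sigma$ at maximal distance from the origin, so that $h_x$ is invertible. The condition that $B_x$ is not symmetric is $\mathcal C^1$-open in $\gamma$. By adding to $\gamma$ a tangent field which vanishes at $x$, one can add any endomorphism of $T_x$ to $S_x$. Since $\dim T_x\geq2$, the condition is also $\mathcal C^\infty$-dense. \qed

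\subsection{Rigidity (Proof of Theorem \ref{th:rigid})}

Under (iii), every $\Pi_x$ is an orthogonal projection for the scalar product $v\cdot A^{-1}w$. So $(N)$ holds and Theorem~\ref{th:criterion} gives (i), which contains (ii). From now on we assume (ii) and prove (iii). By Theorem~\ref{th:B}, every $B_x$ is symmetric and non-negative.

\medskip
\noindent\textbf{Step 1: $\gamma$ derives from a potential.} Let $O$ be an open subset of $\Sigma$ which $\nu$ maps diffeomorphically onto a simply connected open subset of the sphere. On the cone $\Omega=\{t\nu(x):t>0,\ x\in O\}$, define $\Gamma(t\nu(x))=\gamma(x)/t$. This field is homogeneous of degree $-1$ and $\Gamma(q)\cdot q=1$. Differentiating these two relations gives $D\Gamma(q)q=D\Gamma(q)^Tq=-\Gamma(q)$. Hence, at $q=\nu(x)$,
\begin{equation}\label{eq:BGamma}
B_x(\xi,\eta)=(D\Gamma+\Gamma\otimes\Gamma)h_x\xi\cdot h_x\eta .
\end{equation}
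So $D\Gamma(q)$ is symmetric as a form on $q^\perp$, and then on $\R^d$. It follows that $\Gamma=\nabla\log H$ on $\Omega$, where $H$ is smooth, positive and homogeneous of degree $1$. Set
\[
\Phi=\tfrac12H^2,\qquad A=D^2\Phi=H\,D^2H+\nabla H\otimes\nabla H .
\]
By homogeneity,
\begin{equation}\label{eq:Euler}
A(q)q=\nabla\Phi(q)=H(q)^2\,\Gamma(q),\qquad D^3\Phi(q)[q,\cdot,\cdot]=0 .
\end{equation}
In Steps 2 to 4 we prove that
\begin{equation}\label{eq:claim}
D^3\Phi=0\quad\text{at every point of $\Omega$ where $A$ is positive definite.}
\end{equation}

\medskip
\noindent\textbf{Step 2: small loops produce rotations.} Assume that $A(\nu(x_*))$ is positive definite. For $x$ near $x_*$, evaluate $A$ and $H$ at $\nu(x)$, and define the scalar product $g_x(v,w)=v\cdot A^{-1}w$. By \eqref{eq:Euler}, $A^{-1}\gamma(x)=H^{-2}\nu(x)$. So $\Pi_x$ is the $g_x$-orthogonal projection onto $T_x$. Differentiating $\gamma=H^{-2}\nabla\Phi(\nu)$ along $\Sigma$ shows that $S_x\xi-H^{-2}Ah_x\xi$ is a multiple of $\gamma(x)$. In other words,
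\begin{equation}\label{eq:Sh}
H^2A^{-1}S_x\xi-h_x\xi\in\R\,\nu(x).
\end{equation}
In particular $S_x$ is invertible, and $h_x\xi\cdot v=H^2g_x(S_x\xi,v)$ for $v\in T_x$. For $E=\xi\otimes\eta-\eta\otimes\xi$, this gives
\[
S_xEh_xv=H^2\big(g_x(S_x\eta,v)\,S_x\xi-g_x(S_x\xi,v)\,S_x\eta\big).
\]
Consequently, the rotation by $\pi/2$ in any two-dimensional plane of $(T_x,g_x)$ is of the form $e^{-S_xEh_x}$, with $\xi$ and $\eta$ bounded uniformly for $x$ near $x_*$. Lemma~\ref{lem:loop} realises it by a loop at $x$, up to an error $O(1/k)$.

\medskip
\noindent\textbf{Step 3: loops at two points.} Write $g=g_{x_*}$ and fix $\xi\in T_*$. Let $L$ be the $g$-symmetric endomorphism of $T_*$ defined by $2g(Lv,w)=(\partial_\xi g_x)(v,w)$ at $x=x_*$. We show that $L$ is a multiple of the identity.

If not, let $e_1,e_2$ be $g$-orthonormal eigenvectors with eigenvalues $\lambda_1>\lambda_2$, and let $R$ be the rotation by $\pi/2$ in their plane. Then $L'=L-R^{-1}LR$ satisfies $L'e_1=(\lambda_1-\lambda_2)e_1$.

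For small $r>0$, let $y=\chi(r\xi)$ and let $F:T_*\to T_y$ be the restriction of $\Pi_y$. Since $\Pi_y$ is $g_y$-orthogonal and $v-Fv=O(r)$, we have for unit vectors $v,w\in T_*$
\[
g_y(Fv,Fw)=g_y(v,w)+O(r^2)=g\big((I+2rL)v,w\big)+O(r^2).
\]
The polar decomposition of $F$ is therefore $F=W(I+rL)+O(r^2)$, where $W$ is an isometry from $(T_*,g)$ to $(T_y,g_y)$. By \eqref{eq:step}, $PF=I+O(r^2)$, so that $P=(I-rL)W^{-1}+O(r^2)$ on $T_y$.

Let $k\geq r^{-2}$, and call the following loop at $x_*$ a cycle. Go from $x_*$ to $y$, follow the loop of Step 2 for the rotation $WRW^{-1}$, return to $x_*$, and follow the loop of Step 2 for $R^{-1}$. A cycle acts on $T_*$ as
\[
R^{-1}(I-rL)R\,(I+rL)+O(r^2)=I+rL'+O(r^2).
\]
Take $r=j^{-3}$ and $k=\lceil2^{j/8}\rceil$, and let $\ell_j$ consist of $j^3$ cycles. Then $\Pi_{\ell_j}\to e^{L'}P$, whose spectral radius is greater than $1$. The number of letters is at most $Cj^3k^3\leq C2^{j/2}$. A subword consists of at most $1/r$ complete cycles and two pieces of a cycle, so its product is bounded.

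To estimate $\|\ell_j\|_p$, write each letter as the base point ($x_*$ or $y$) of its small loop plus a remainder. The base points make $2/r$ jumps of size $O(r)$. The remainders have size $O(1/k)$ and total variation $O(k/r)$. So for $p>2$,
\[
\|\ell_j\|_p\leq Cr^{1-1/p}+C\big(k^{2-p}/r\big)^{1/p}\leq Cj^{-3/2}+C\big(j^3\,2^{-(p-2)j/8}\big)^{1/p},
\]
which is summable. Lemma~\ref{lem:spectral} now contradicts (ii).

\medskip
\noindent\textbf{Step 4: proof of \eqref{eq:claim}.} Consider the symmetric trilinear form on $T_*$ given by
\[
c(z,v,w)=-H^2\,D^3\Phi\,[A^{-1}z,A^{-1}v,A^{-1}w],
\]
with all functions evaluated at $\nu_*$. By \eqref{eq:Sh} and \eqref{eq:Euler},
\[
(\partial_\xi g_x)(v,w)=-D^3\Phi\,[h\xi,A^{-1}v,A^{-1}w]=c(S\xi,v,w).
\]
Since $S$ is invertible, Step 3 gives $c(z,v,w)=\alpha(z)g(v,w)$ for some linear form $\alpha$. As $\dim T_*\geq2$, each $z$ is $g$-orthogonal to some $g$-unit vector $v\in T_*$, and then
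\[
\alpha(z)=c(z,v,v)=c(v,z,v)=\alpha(v)g(z,v)=0 .
\]
So $c=0$. Since $A^{-1}T_*$ and $\nu_*=H^2A^{-1}\gamma_*$ span $\R^d$, \eqref{eq:Euler} yields $D^3\Phi(\nu_*)=0$. This proves \eqref{eq:claim}, by homogeneity.

\medskip
\noindent\textbf{Step 5: conclusion.} Assume that $D$ is strongly convex. Then $\nu$ is a diffeomorphism onto the sphere, which is simply connected because $d\geq3$. So we can take $\Omega=\R^d\setminus\{0\}$. Let $q_0$ minimise $\Phi$ on the unit sphere. The function $\Phi(q)-\Phi(q_0)|q|^2$ is non-negative and vanishes at $q_0$, so $A(q_0)\geq2\Phi(q_0)I$. By \eqref{eq:claim}, the closed subset $\{A=A(q_0)\}$ of $\Omega$ is also open. Hence $A$ is constant, and (iii) follows from \eqref{eq:Euler}.

In the analytic case, the map $\gamma/|\gamma|$ is homotopic to $\nu$. By the Poincar\'e-Hopf theorem its degree is, up to sign, the Euler characteristic of $\overline D$. So it has a regular point, at which $S_x$ is invertible. We have seen that $h_x$ is invertible somewhere too. The functions $\det S_x$ and $\det h_x$ are analytic on the connected manifold $\Sigma$, so both are non-zero on some small open set $O$, to which Step 1 applies. There $B_x$ is positive definite. By \eqref{eq:BGamma}, $D^2H(q)=H(D\Gamma+\Gamma\otimes\Gamma)(q)$ is non-negative with kernel $\R q$, and so $A$ is positive definite. By \eqref{eq:claim}, $A$ is constant on $\Omega$. Thus the identity in (iii) holds on $O$, and on $\Sigma$ by analytic continuation. \qed

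\section{Application: reflected equations driven by a scalar signal}\label{sec:scalar}

In this section we prove Theorem~\ref{th:scalar} and Corollary~\ref{cor:Gassiat}. The Doss-Sussmann representation reduces \eqref{eq:RDE} to a Skorokhod problem with oblique reflection, whose input moves along a line. Such an input cannot realise arbitrary words, but it can alternate between the two ends of a chord.

\subsection{Reduction to an additive input}

\begin{lemma}\label{lem:DS}
Let $\Theta$ be a smooth diffeomorphism between open subsets of $\R^d$ such that $D\Theta\,f$ is a constant vector $e$. On a time interval during which $Y$ stays in a compact subset of the domain of $\Theta$, Equation \eqref{eq:DS} is equivalent to
\[
\Theta(Y_t)-\Theta(Y_s)=(X_t-X_s)e+\int_s^tD\Theta(Y_r)\gamma(Y_r)\,dK_r,\qquad s\leq t .
\]
\end{lemma}

\begin{proof}
By subdividing, we may assume that the interval is short. Let $s$ be its left end, and put $Z^s_t=U_{X_s}(Z_t)=U_{X_s-X_t}(Y_t)$. By the chain rule for continuous paths of bounded variation, \eqref{eq:DS} is equivalent to $dZ^s_t=DU_{X_s-X_t}(Y_t)\gamma(Y_t)\,dK_t$. For small $r$ we have $\Theta\circ U_r=\Theta+re$, and hence $D\Theta(U_r)\,DU_r=D\Theta$. So $\Theta(Z^s_t)=\Theta(Y_t)-(X_t-X_s)e$, and a second use of the chain rule gives the result.
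\end{proof}

Such a map $\Theta$ exists near any point where $f\neq0$. The signs of $\kappa$ and $\bb$ do not depend on the coordinates. Indeed, the Lie bracket and $\Pi_x$ are intrinsic, while $u$ and $\gamma$ are defined up to positive factors, and these only multiply $\kappa$ and $\bb$ by positive numbers on $\{u=0\}$. In coordinates where $f=e$, we have $u=\nu\cdot e$, and on $\{u=0\}$,
\begin{equation}\label{eq:kb}
\kappa(x)=h_xe\cdot e,\qquad\bb(x)=B_x(e,e).
\end{equation}

\subsection{Uniqueness and non-uniqueness (Proof of Theorem \ref{th:scalar})}

We begin with (ii). Two solutions can only separate at a point $x_*\in\Sigma$. If $u(x_*)\neq0$, we can choose $\Theta$ so that the image of $\Sigma$ is flat. If $u(x_*)=0$, then $B$ is positive at $\Theta(x_*)$ by \eqref{eq:kb}. In both cases the transformed problem satisfies $(N)$ at $\Theta(x_*)$, by Lemma~\ref{lem:plane}, and Proposition~\ref{prop:comp} rules out the separation.

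We turn to (i). All the paths below stay close to $x_*$. So by Lemma~\ref{lem:DS} and \eqref{eq:kb}, we may assume that $f=e\in T_*$, with $he\cdot e<0$ and $Se\cdot he<0$, in the notation of Subsection~\ref{sub:loops}.

\medskip
\noindent\textbf{Step 1: one swing of the signal.} For $x\in\Sigma$ near $x_*$, write $\rho(x+se)=s\,\psi(x,s)$. The function $\psi$ is smooth, $\psi(x,0)=u(x)$ and $\partial_s\psi(x_*,0)=\frac12he\cdot e<0$. The implicit function theorem gives a smooth function $\tau$ with $\psi(x,\tau(x))=0$ and $\tau(x_*)=0$. It has the sign of $u$, and $\partial_e\tau(x_*)=-2$. The point $\iota(x)=x+\tau(x)e$ lies on $\Sigma$, the chord from $x$ to $\iota(x)$ lies in $\overline D$, and $\tau\circ\iota=-\tau$.

Let $(\sigma_s)$ be the flow on $\Sigma$ of the tangent field $v(x)=\Pi_xe=e-u(x)\gamma(x)$. Near $x_*$ we have $\partial_v\tau<0$. Start from $x$, and let the signal move monotonically by a small amount $\Delta$ such that
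\begin{equation}\label{eq:legit}
\Delta\geq\tau(x)>0\qquad\text{or}\qquad\Delta\leq\tau(x)<0 .
\end{equation}
A solution is obtained by crossing the chord to $\iota(x)$, and then sliding along $\Sigma$ with $dY=v(Y)\,dX$ and $dK=-u(Y)\,dX$. Indeed, during the sliding, $\tau(Y)$ and $u(Y)$ keep the sign opposite to that of $\Delta$, so $K$ increases. The final position is
\[
F_\Delta(x)=\sigma_{\Delta-\tau(x)}(\iota(x)).
\]
This formula defines a smooth map of $(\Delta,x)$ near $(0,x_*)$. At $\Delta=\tau(x)$, its derivative in a direction $w\in T_x$ is $w+(\partial_w\tau)\big(e-v(\iota(x))\big)$. This vector is tangent at $\iota(x)$ and differs from $w$ by a multiple of $\gamma(\iota(x))$. Therefore
\begin{equation}\label{eq:DF}
DF_\Delta(x)w=\Pi_{\iota(x)}w\qquad\text{if }\Delta=\tau(x).
\end{equation}

\medskip
\noindent\textbf{Step 2: a first trajectory.} For $k\geq k_0$, with $k_0$ large, set
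\[
a_k=\Big(\frac2{k\,|Se\cdot he|}\Big)^{1/2},\qquad\delta_k=a_k-a_{k+1},\qquad\epsilon_k=(-1)^k .
\]
Note that $\delta_k$ is of exact order $k^{-3/2}$. We claim that there are points $y_k\in\Sigma$ with $y_k=\sigma_{\epsilon_k\delta_k}(\iota(y_{k+1}))$ and
\begin{equation}\label{eq:yk}
\tau(y_k)=-2\epsilon_ka_k+O(a_k^2),\qquad y_k=x_*+\epsilon_ka_ke+O(a_k^2).
\end{equation}
The midpoint $\mu(x)=x+\frac12\tau(x)e$ of the chord is invariant under $\iota$. So along the recursion, $\mu(y_k)$ and $\epsilon_k\tau(y_k)$ only change during the sliding, by $O(\delta_k)$. If the recursion is started from $x_*$ at an index $J$, this gives $|y_k-x_*|\leq Ca_k$ for $k_0\leq k\leq J$. Letting $J\to\infty$ along a subsequence, we get an infinite sequence with the same bound. During the $k$-th sliding we then have $\partial_v\tau=-2+O(a_k)$ and $\partial_v\mu=O(a_k)$. Summing the increments over the indices at least $k$ gives \eqref{eq:yk}.

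Put $\Delta_k=\tau(y_{k+1})+\epsilon_k\delta_k$, so that $y_k=F_{\Delta_k}(y_{k+1})$.

\medskip
\noindent\textbf{Step 3: a second trajectory.} We work in the chart $x\mapsto P(x-x_*)$. By \eqref{eq:yk}, the points $y_{k+1}$ and $\iota(y_{k+1})$ have coordinates $-\epsilon_ka_ke+O(a_k^2)$ and $\epsilon_ka_ke+O(a_k^2)$. So \eqref{eq:DF} and \eqref{eq:step} give
\[
DF_{\Delta_k}(y_{k+1})=I-2a_k^2\,Se\otimes he+O(a_k^3+\delta_k)=I+\frac4kQ+O(k^{-3/2}),
\]
where $Q=(Se\otimes he)/(Se\cdot he)$ is a projection of rank one. Let $\|w\|=\max(|Qw|,|w-Qw|)$, and consider the recursion $y_k+w_k=F_{\Delta_k}(y_{k+1}+w_{k+1})$. As long as $\|w_{k+1}\|\leq(k+1)^{-2}$, it reads
\[
w_k=w_{k+1}+\frac4kQw_{k+1}+O\big(k^{-3/2}\|w_{k+1}\|\big).
\]
For $k_0$ large, it preserves the cone $\{\|w\|=|Qw|\}$, and in this cone $\|w_k\|\geq(1+3/k)\|w_{k+1}\|$. Hence $k^2\|w_k\|\geq(k+1)^2\|w_{k+1}\|$.

Start the recursion at an index $J$ from $w_J=s\,Se$, and increase $s$ from $0$ until $\max_{k_0\leq k\leq J}k^2\|w_k\|$ first reaches $1$. The maximum is then attained at $k_0$. Letting $J\to\infty$ along a subsequence, we obtain points $\widetilde y_k\in\Sigma$ with
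\[
\widetilde y_k=F_{\Delta_k}(\widetilde y_{k+1}),\qquad|\widetilde y_k-y_k|\leq Ck^{-2},\qquad\widetilde y_{k_0}\neq y_{k_0}.
\]
Since $k^{-2}=o(\delta_k)$, Condition \eqref{eq:legit} holds for $\Delta=\Delta_k$ at both $y_{k+1}$ and $\widetilde y_{k+1}$, if $k_0$ is large.

\medskip
\noindent\textbf{Step 4: the signal.} Let $t_k=T\log k_0/\log k$, and let $X$ be affine on $[t_{k+1},t_k]$ with increment $\Delta_k$. Step 1 gives two solutions on $(0,T]$, with $Y_{t_k}=y_k$ and $\widetilde Y_{t_k}=\widetilde y_k$. Both stay within $Ca_k$ of $x_*$ on $(0,t_k]$. The increments of $K$ and $\widetilde K$ on $[t_{k+1},t_k]$ are $O(a_k\delta_k)$, which is summable. By the equation, $X$ has a limit at $0$, which we take to be $0$, and $\osc_{[0,t_k]}X\leq Ca_k$. So both pairs are solutions on $[0,T]$ started from $x_*$.

Finally, let $\beta<\frac12$. Since $t_k-t_{k+1}\geq(Ck\log^2k)^{-1}$, we have $a_k\leq C_\beta(t_{k+1}-t_{k+2})^\beta$. Let $s<t$ with $t\in[t_{k+1},t_k]$. If $s\leq t_{k+2}$, the bound on the oscillation gives $|X_t-X_s|\leq C_\beta(t-s)^\beta$. Otherwise $[s,t]$ is covered by two affine pieces, on each of which the same bound holds. Hence $X\in\Ch$. \qed

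\begin{proof}[Proof of Corollary \ref{cor:Gassiat}]
Fix $x_*\in\Sigma$ and a unit vector $e\in T_*$. Let $f(y)=e+G(y-x_*)$ near $\overline D$, for a matrix $G$. Since $\gamma=\nu$, we have at $x_*$
\[
\partial_\xi u=he\cdot\xi+\nu_*\cdot G\xi\quad(\xi\in T_*),\qquad\zeta=he-PG\nu_* .
\]
These expressions involve two different blocks of $G$. So we can arrange that $\partial_\xi u=-e\cdot\xi$ and $\zeta=e$. Then $\kappa(x_*)=\bb(x_*)=-1$, and Theorem~\ref{th:scalar}(i) applies.
\end{proof}

\begin{remark}
The construction is local, and it is explicit for $f(y)=(y_2,y_1)$ with normal reflection in the half-plane $\{y_1<1\}$, starting from $(1,0)$. This is the vector field of \cite{Gas}, with the wall displaced and the second driver removed. A swing of size $\Delta\geq2\operatorname{artanh}y$ takes $(1,-y)$ to $(1,y+\Delta-2\operatorname{artanh}y)$. It multiplies small differences by $(1+y^2)/(1-y^2)$, in agreement with Step~3.
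\end{remark}

\appendix
\section{Proofs of technical results}

\begin{proof}[Proof of Lemma \ref{lem:pen}]
Let $Y=X+\int_0^\cdot\gamma(Y)\,dK$ with $K$ continuous and non-decreasing. Assume that $|\rho(Y_s)|$, $\osc_{[s,t]}X$ and $K_t-K_s$ are all at most $c$. Then $Y$ stays within distance $Cc$ of a point of $\Sigma$ on $[s,t]$. We have $\rho(Y_t)-\rho(Y_s)=a\cdot(Y_t-Y_s)$, where $a$ is the average of $\nabla\rho$ over the segment from $Y_s$ to $Y_t$. If $c$ is small, then $|a|\leq1$ and $a\cdot\gamma(Y_r)\geq\frac12$ for $r\in[s,t]$. Therefore
\begin{equation}\label{eq:height}
\rho(Y_t)-\rho(Y_s)\geq\tfrac12(K_t-K_s)-|X_t-X_s| .
\end{equation}

(i) Assume first that $0<K_t-K_s\leq c$. Let $s'$ and $t'$ be the first and last times in $[s,t]$ at which $\rho(Y)\leq0$. Then $K_t-K_s=K_{t'}-K_{s'}$ and $\rho(Y_{t'})-\rho(Y_{s'})\leq\eps$. So \eqref{eq:height} on $[s',t']$ gives
\[
K_t-K_s\leq2(\osc_{[s,t]}X+\eps)\leq c/2 .
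\]
The same argument on $[s,r]$ shows that the continuous function $r\mapsto K_r-K_s$ never takes the value $c$ on $[s,t]$. Hence the assumption $K_t-K_s\leq c$ always holds.

(ii) Let $\omega>\omega_X(1/n)$ with $5\omega\leq c$. Suppose that $\rho(Y^n)$ reaches $-5\omega$, for the first time at $t$. Let $s$ be the last time before $t$ at which it equals $-3\omega$. On $[s,t]$, the derivative of $K^n$ lies between $3n\omega$ and $5n\omega$. If $t-s\leq1/n$, then \eqref{eq:height} gives $-2\omega\geq-\omega$. If $t-s>1/n$, then \eqref{eq:height} on $[t-1/n,t]$ gives $\rho(Y^n_t)\geq-5\omega+\frac32\omega-\omega$. Both are impossible. We conclude by letting $\omega$ decrease to $\omega_X(1/n)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:realise}]
After dropping finitely many terms, we may assume that all the $w_i$ are small, and that all the $x_i$ lie in the image of a small ball under a chart of $\Sigma$. Put $\lambda_i=|w_i|+|w_{i-1}|$ and $z_i=x_i+\lambda_i\nu(x_i)$. Recall that for small $\lambda$, the closed ball of radius $\lambda$ around $x+\lambda\nu(x)$ lies in $\overline D$.

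On the interval $[T/(i+1),T/i]$, we move the pair $(Y,\widetilde Y)$ along Lipschitz paths from $(z_{i+1},z_{i+1}+w_i)$ to $(z_i,z_i+w_{i-1})$. There are two phases, during which $K$ and $\widetilde K$ are constant unless stated otherwise.

\emph{First phase.} Let $\sigma$ go from $x_{i+1}$ to $x_i$ along a segment of the chart, and let $\lambda$ go affinely from $\lambda_{i+1}$ to $\lambda_i$. Set $Y=\sigma+\lambda\nu(\sigma)$ and $\widetilde Y=Y+w_i$. Both points lie in $\overline D$, because $\lambda\geq|w_i|$.

\emph{Second phase.} Keep $\sigma=x_i$, and let $s_i=|\nu(x_i)\cdot w_i|-C_0|w_i|^2$. If $s_i\leq0$, then $w_{i-1}=w_i$ and nothing moves. If $s_i>0$ and $\nu(x_i)\cdot w_i>0$, proceed as follows.
\begin{enumerate}[label=(\alph*)]
\item Translate both points by $-\lambda_i\nu(x_i)$, so that $Y=x_i$.
\item Keep $Y$ at $x_i$ and increase $K$ by $s$, while $\widetilde Y=x_i+w_i-s\gamma(x_i)$, for $s$ going from $0$ to $s_i$.
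\item Translate both points by $\lambda_i\nu(x_i)$.
\end{enumerate}
The points stay in $\overline D$ during (b) by \eqref{eq:inside}. They do so during (a) and (c) because $\rho$ increases in the direction $\nu(x_i)$ near $x_i$. At the end, their difference is $\Psi_{x_i}(w_i)=w_{i-1}$. If $s_i>0$ and $\nu(x_i)\cdot w_i<0$, first translate both points by $-w_i$, then apply (a) to (c) with the two solutions exchanged and $-w_i$ in place of $w_i$, and finally translate by $w_{i-1}$. The two extra translations take place in the ball of radius $\lambda_i$ around $z_i$.

At all times in $(0,T]$ we have $dY-\gamma(Y)\,dK=d\widetilde Y-\gamma(\widetilde Y)\,d\widetilde K$. The total increase of $K+\widetilde K$ is at most $\sum_i|w_i|$, and $Y_t,\widetilde Y_t\to x_*$ as $t\to0$. Taking $K_0=\widetilde K_0=0$, both pairs therefore solve $SP(X)$ for $X=Y-\int_0^\cdot\gamma(Y)\,dK$. They differ by $w_0\neq0$ at time $T$.

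The total variation of $X-\sigma$ is at most $C\sum_i\lambda_i<\infty$. In the chart, $\sigma$ is the piecewise affine interpolation of $(x_i)$, so $\|\sigma\|_p\leq C\|(x_i)\|_p$. If this is finite for all $p>2$, let $p_k=2+1/k$ and let $V_k(t)$ be the $p_k$-th power of the $p_k$-variation of $X$ on $[0,t]$. The function $V_k$ is continuous, and $|X_t-X_s|^{p_k}\leq V_k(t)-V_k(s)$. Use
\[
t+\sum_{k\geq1}2^{-k}\frac{V_k(t)}{1+V_k(T)},
\]
rescaled to $[0,T]$, as a new time. The input becomes $1/p_k$-H\"older continuous for every $k$, and it remains locally Lipschitz on $(0,T]$.
\end{proof}

\end{document}
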